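# A dimension-free weak type (1,1) bound for the Hardy–Littlewood maximal operator over Euclidean balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centered Hardy–Littlewood maximal operator over Euclidean balls is of weak type (1,1) with a constant independent of the dimension. This answers a 1983 question of Stein and Strömberg. We deduce the same bound for the maximal truncations of the vector Riesz transform.

## 1. Introduction

For $f\in L^1(\mathbb R^n)$ let
$$Mf(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f|,\qquad \mathcal R^*f(x)=\sup_{\varepsilon>0}\Big|c_n\int_{|y|>\varepsilon}\frac{y}{|y|^{n+1}}f(x-y)\,dy\Big|,$$
where $c_n=\Gamma(\frac{n+1}2)\pi^{-(n+1)/2}$.

Stein proved that $M$ has dimension-free $L^p$ bounds for $p>1$. Stein and Strömberg [14] proved a weak type (1,1) bound $O(n)$ and asked whether the constant is bounded. Stein repeated the question in [13]. Spector and Stockdale [12] recently obtained $O(\sqrt n\log n)$, and $O(\log n)$ for the smaller heat maximal operator. The preprint [16] studies the growth of these constants further and records the dimension-free bound as open. For cubes the constants are unbounded, by a theorem of Aldaz [1]. See [8] for general metric spaces.

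**Theorem 1.** There is an absolute constant $C$ such that for all $n\ge1$, $f\in L^1(\mathbb R^n)$ and $\lambda>0$,
$$|\{Mf>\lambda\}|\le C\lambda^{-1}\|f\|_1.$$

The same bound follows for the maximal operator of every radially decreasing probability kernel, including the heat kernel. Interpolation gives $\|M\|_{p\to p}\le Cp/(p-1)$ in every dimension.

Kucharski, Wróbel and Zienkiewicz [4] proved dimension-free $L^p$ bounds for maximal Riesz transforms when $1<p<\infty$. Ouyang, Spector and Stockdale [10] proved the endpoint bound for the untruncated transform. As noted in [17], their argument does not cover maximal truncations. We settle this endpoint too.

**Theorem 2.** There is an absolute constant $C$ such that $|\{\mathcal R^*f>\lambda\}|\le C\lambda^{-1}\|f\|_1$ for all $n$, $f$ and $\lambda$.

**Method.** Ball averages solve a damped wave system. This yields a dimension-free bound for a parabolic capacity of their level sets in space-time (§2). In general, such a bound does not control the measure of the spatial projection. The obstruction is of the kind found in the counterexamples of Ornstein [9] and Tao [15]. We show that it disappears for sets whose complements have a weak convexity property (§§3–5).

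We use a nonlinear recursion on a tree, in the spirit of Lyons [6] and Pemantle–Peres [11], and the associated spine process [7]. The idea of exploiting convexity by perturbing a drift along itself comes from Eldan–Lee [3] and Lehec [5].

**Conventions.** The constants $C,c$ and those implicit in $\lesssim$ and $O(\cdot)$ are absolute. We write $H_t=e^{t\Delta/2}$, $\omega_n$ for the volume of the unit ball, and $\|\cdot\|$ for the $L^2$ norm. By $\mathbb T$ we mean a cubic torus of dimension $n$ and arbitrary size, with Lebesgue measure. Functions on $\mathbb T$ are periodic functions on $\mathbb R^n$.

Apart from standard stochastic calculus and martingale inequalities, Theorem 1 uses only the Hopf–Dunford–Schwartz inequality [2]: for $f\geq0$,
$$|\{\mathcal Af>\lambda\}|\lesssim\lambda^{-1}\|f\|_1,\qquad \mathcal Af=\sup_{T>0}\frac1T\int_0^TH_tf\,dt. \tag{1}$$

## 2. Reduction to a covering theorem

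**Theorem 3.** Let $E_t^\sigma\subset\mathbb T$, for $1\le t\le2$ and $0\le\sigma\le2$, be Borel sets with the midpoint property
$$x\in E_t^\sigma,\quad |d|^2\le\sigma'-\sigma\quad\Longrightarrow\quad x+d\in E_t^{\sigma'}\ \text{ or }\ x-d\in E_t^{\sigma'}. \tag{MP}$$
Let the function $u=u_t(x)\ge0$ and the vector field $G$ be smooth on $\mathbb T\times[1,4]$. Assume
$$\partial_tu\ge\operatorname{div}G,\qquad u_t\ge1\ \text{ on }E_t^2.$$
Let $F$ be a Borel subset of $\bigcup_tE_t^0$, where $t$ runs over the dyadic rationals in $(1,2]$. Assume that $H_s\int_2^4u_t\,dt\le\frac14$ on $F$ for all $s\in[3,4]$. Then
$$|F|\lesssim\int_1^4\big(\|\nabla u_t\|^2+\|G_t\|^2\big)\,dt.$$

Taking $d=0$ in (MP) shows that the sets increase with $\sigma$.

We now deduce Theorem 1. By approximation, periodization and homogeneity, it suffices to show $|\{Mf>e^{11}\}|\lesssim\|f\|_1$ for smooth $f\ge0$ on $\mathbb T$.

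### 2.1. Two extra dimensions

Put $N=n+2$ and regard $f$ as a function on $\mathbb R^N$ independent of the last two variables. Define
$$v(x,r)=\frac1{\omega_N}\int_{|z|<1}f(x+rz)\,dz,\qquad p(x,r)=\frac1{\omega_N}\int_{|z|<1}z\,f(x+rz)\,dz.$$
The last two components of $p$ vanish, and $|p|\le v$. Integrating out the extra variables gives
$$r^Nv(x,r)=\frac N{2\omega_n}\int_{\mathbb R^n}(r^2-|y-x|^2)_+f(y)\,dy. \tag{2}$$
Restricting the integral to $|y-x|<\varrho$, where $r^2=(1+2/N)\varrho^2$, shows that $Mf\le e\sup_rv(\cdot,r)$.

By (2) and the convexity of $a\mapsto a_+$, the sets
$$E_t^\sigma=\big\{x:(Nt+\sigma)^{N/2}\,v(x,\sqrt{Nt+\sigma})>e^{10}(Nt)^{N/2}\big\}$$
satisfy (MP) for all $\sigma'\ge\sigma\ge0$.

### 2.2. An energy estimate

Differentiation and the divergence theorem give
$$\partial_rv=\operatorname{div}p,\qquad \partial_rp=\nabla v-\frac{N+1}r\,p,\qquad \partial_rv\ge-\frac Nr\,v.$$
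Hence, for smooth $\Psi$,
$$\partial_r\Big[\Psi(v)+\tfrac12\Psi''(v)|p|^2\Big]=\operatorname{div}(\Psi'(v)p)-\Big[\frac{N+1}r\Psi''(v)+\tfrac12\Psi'''(v)\partial_rv\Big]|p|^2. \tag{3}$$
Set
$$L=\log(1+v),\qquad g=\frac p{1+v},\qquad \mu=\frac{N+1}r+\partial_rL,\qquad w=L-\tfrac12|g|^2.$$
Then $\mu\ge0$, $|g|\le\min(1,L)$ and $0\le w\le v$. The choice $\Psi(v)=\log(1+v)$ in (3), and the equation for $p$, give
$$\partial_rw=\operatorname{div}g+\mu|g|^2,\qquad \nabla L=\partial_rg+\mu g. \tag{4}$$

Next take $\Psi(v)=4(\sqrt{1+v}-1)$. The right side of (3) becomes a divergence plus $(\frac{N+1}{4r}+\frac34\mu)e^{L/2}|g|^2$. The bracket on the left is at most $2v$, and it is nonnegative at $r=0$. Integrating, we obtain
$$\int_0^\infty\!\!\int_{\mathbb T}\Big(\frac Nr+\mu\Big)e^{L/2}|g|^2\,dx\,dr\le8\|f\|_1. \tag{5}$$
Let $\mathcal E$ be the part of this integral with $\sqrt N\le r\le3\sqrt N$.

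### 2.3. The test function

Let $\ell=N^{-1/2}$, and let a bar denote the average over $[r,r+\ell]$. For $1\le t\le4$ put
$$r(t)=\sqrt{Nt+4},\qquad u_t=H_{1/N}\bar w(\cdot,r(t)),\qquad G_t=r'(t)H_{1/N}\bar g(\cdot,r(t)).$$
Only radii in $[\sqrt N,3\sqrt N]$ occur, and $r'(t)\asymp\sqrt N$. By (4), $\partial_tu\ge\operatorname{div}G$.

If $r\in[r(t),r(t)+\ell]$, then $r^2\le Nt+10$. Since $r^Nv$ increases with $r$, on $E_t^4$ we have $v(\cdot,r)\ge e^5$, and so $\bar w(\cdot,r(t))\ge4$. A centered Gaussian vector $d\in\mathbb R^n$ with covariance $N^{-1}\mathrm{Id}$ satisfies $|d|^2\le2$ with probability at least $\frac12$. By symmetry and (MP), $H_{1/N}1_{E_t^4}\ge\frac14$ on $E_t^2$. Thus $u_t\ge1$ on $E_t^2$.

By (4),
$$\nabla\bar L=\ell^{-1}\big(g(r+\ell)-g(r)\big)+\overline{\mu g}.$$
Since $\mu e^{-L/2}\le\frac{N+1}r-2\partial_re^{-L/2}$, we have $\overline{\mu e^{-L/2}}\le4\sqrt N$. Cauchy–Schwarz then gives
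$$|\overline{\mu g}|^2\le4\sqrt N\;\overline{\mu e^{L/2}|g|^2}.$$
Also $\|\nabla H_{1/N}|g|^2\|^2\le N\|g\|^2$, because $|g|\le1$. As $dt\asymp N^{-1/2}dr$, these bounds yield
$$\int_1^4\big(\|\nabla u_t\|^2+\|G_t\|^2\big)dt\lesssim\mathcal E.$$

### 2.4. Proof of Theorem 1

Since $w\le v$,
$$\int_2^4u_t\,dt\lesssim H_{1/N}\int_{\sqrt N}^{3\sqrt N}v\,\frac{dr}r.$$
We compare kernels on $\mathbb R^N$, as in [14]. The kernel of the last integral is at most
$$(N\omega_N)^{-1}\max(|z|,\sqrt N)^{-N}\,1_{|z|\le3\sqrt N}.$$
The kernel of $\int_{1/4}^{18}H_t\,dt/t$ is radially decreasing and equals
$$\frac2{N\omega_N|z|^N}\Pr\big(|z|^2/18\le\chi_N^2\le4|z|^2\big).$$
For $N\le|z|^2\le9N$ the probability is at least $\Pr(N/2\le\chi_N^2\le4N)\ge c$. So the second kernel dominates a constant multiple of the first. It follows that $H_s\int_2^4u_t\,dt\lesssim\mathcal Af$ for $3\le s\le4$.

Theorem 3 now gives, for a small absolute $c$,
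$$\Big|\Big\{\sup_{N<r^2\le2N}v>e^{10},\ \ \mathcal Af\le c\Big\}\Big|\lesssim\mathcal E.$$
Rescale this estimate to each range $2^kN<r^2\le2^{k+1}N$, $k\in\mathbb Z$. The corresponding ranges of integration in (5) have bounded overlap. Summing and using (1) proves Theorem 1. ∎

## 3. A diffusion on the dyadic tree

In §§3–5 we assume the hypotheses of Theorem 3.

Fix a large integer $J$. The *nodes* are the dyadic intervals $I\subset(1,2]$ of length $2^{-j}$, where the generation $j$ satisfies $0\le j\le J$. Those of generation $J$ are *leaves*. Let $t_I$ be the right endpoint of $I$.

Put $s_j=2-2^{1-j}$ and $S=s_{J+1}<2$. A *state* is a triple $(I,s,x)$ with $I$ of generation $j$ and $s\in[s_j,s_{j+1})$. For leaves we also allow $s=S$.

Define $q_I(s,x)\in[4^{-J},1]$ backwards in time. At a leaf, let
$$q_I(S,\cdot)=\min\big(1,\max(4^{-J},\,2u_{t_I}-1)\big).$$
This equals $1$ on $E_{t_I}^2$. If $I$ has generation $j$ and children $I',I''$, let
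$$q_I=\min(1,\,q_{I'}+q_{I''})\quad\text{at time }s_{j+1}.$$
For $s\in[s_j,s_{j+1}]$ let
$$\psi(q_I(s,\cdot))=H_{s_{j+1}-s}\,\psi(q_I(s_{j+1},\cdot)),\qquad \psi(q)=\int_0^qe^{-4\sqrt a}\,da.$$
The functions $q_I$ are uniformly Lipschitz in $x$, and smooth for $s<s_{j+1}$. The field $b=\nabla\log q$ is therefore bounded, although we never use the size of the bound. The chain rule gives
$$\partial_sq+\tfrac12\Delta q=q^{3/2}|b|^2. \tag{6}$$

The *spine* started from a state at time $s_*$ is the following Markov process $(I_s,X_s)$. Between branching times, $dX=b\,ds+dB$ with $B$ a Brownian motion. At a branching time it chooses the child $I'$ with probability $q_{I'}/(q_{I'}+q_{I''})$.

Along any path write $q_s=q_{I_s}(s,X_s)$, and similarly $b_s$. Define
$$K_s=\int_{s_*}^s\sqrt q\,|b|^2+\sum_{\text{branchings in }(s_*,s]}\log^+(q_{I'}+q_{I''}),\qquad Y_s=q_se^{-K_s}.$$
If $X$ is a Brownian motion with any bounded drift, Itô's formula and (6) give
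$$d\log Y=b\cdot dX-\tfrac12|b|^2ds \tag{7}$$
between branchings. At a branching, $Y$ is multiplied by the spine's transition probability. By Girsanov's theorem, **$Y_s/Y_{s_*}$ is the density of the spine up to time $s$** with respect to counting measure on nodes times Wiener measure.

If $q_{s-}<1$ at a branching time, then $K$ does not jump and $q$ jumps downwards.

Let $0<\delta<1$ and $\kappa>0$. Start the spine from a state where $q<\delta$. Let $\tau$ be the first time at which one of the following holds:

* (a) $s=S$ or $q_s\ge\delta$;
* (b) $q_{I_s}(s,X_s+d)+q_{I_s}(s,X_s-d)\le\frac12q_s$ for some $d$ with $|d|^2\le s-s_*$;
* (c) $K_s\ge\kappa$.

By right continuity, one of these holds at $\tau$. On $[s_*,\tau]$ the process $K$ is continuous, $K\le\kappa$ and $Y\le q\le\delta$.

**Lemma 4.** There are absolute constants $\kappa,\delta_0\in(0,\frac1{10}]$ such that $\mathbb EK_\tau\lesssim\sqrt\delta$ whenever $\delta\le\delta_0$.

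We prove this in §4. For a node $I$, let $E_I^\sigma$ be the union of the sets $E_t^\sigma$ over the right endpoints $t$ of the leaves contained in $I$.

**Proposition 5.** There is an absolute constant $C_0$ such that $H_S1_{E^0_{(1,2]}}\le C_0\,q_{(1,2]}(0,\cdot)$.

*Proof.* Put $h_I^\sigma(s,\cdot)=H_{S-s}1_{E_I^\sigma}$. Let $C_*$ be the supremum of $h_I^s(s,x)/q_I(s,x)$ over all states. It is finite because $q\geq4^{-J}$.

At states where $q\ge\delta$ the ratio is at most $1/\delta$. Start the spine from any other state, at time $s_*$. The process $h_{I_s}^{s_*}(s,X_s)/Y_s$ is a martingale between branchings, by (7). It is a submartingale overall, since $h_I\le h_{I'}+h_{I''}$ at branchings. The initial ratio is therefore at most
$$e^\kappa\,\mathbb E\big[h_{I_\tau}^{s_*}(\tau,X_\tau)/q_\tau\big].$$

The quotient inside the expectation is always at most $C_*$. In case (a) it is at most $1/\delta$. In case (b), (MP) gives
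$$h^{s_*}(\tau,X_\tau)\le h^\tau(\tau,X_\tau+d)+h^\tau(\tau,X_\tau-d)\le\tfrac12C_*q_\tau.$$
By Lemma 4 we can fix an absolute $\delta$ for which (c) has probability at most $\frac14$. Then $C_*\le e^{1/10}(\delta^{-1}+\frac34C_*)$, so $C_*\le7/\delta$. ∎

## 4. Proof of Lemma 4

The idea is to speed up or slow down the drift according to random signs. Since (b) fails before $\tau$, at least one of two opposite perturbations remains a plausible sample of the spine. If $Y$ stayed near $\delta$ for too long, the signs could be detected from that sample. This is impossible for a true spine.

Define
$$A(\beta)=\mathbb E\int_{s_*}^\tau(Y_s/\delta)^\beta|b_s|^2\,ds.$$
We will prove
$$A(2\beta)\le2^{-13}A(\beta)+C\beta^{-12},\qquad0<\beta\le\tfrac14. \tag{8}$$
Since $A(\beta)\le A(0)<\infty$, iteration gives $A(\frac12)\lesssim1$. The lemma follows because $\mathbb EK_\tau\le e^{\kappa/2}\sqrt\delta\,A(\frac12)$.

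We use a large absolute constant $\Gamma$, fixed in Step 6. The numbers $\kappa,\delta_0,c_0$ are taken sufficiently small in terms of $\Gamma$. The constants $C,c$ in Steps 1–6 do not depend on $\Gamma$.

Choose $\eta\in[c_0\beta/2,c_0\beta]$ with $1/\eta$ an integer, and put
$$W=\eta^{-4},\qquad\Lambda=W^2,\qquad z_s=(Y_s/\delta)^\beta,\qquad a_s=\frac1\Lambda\int_{s_*}^{s\wedge\tau}z|b|^2.$$
Note that $z\le1$ on $[s_*,\tau]$.

Fix an integer $m\ge0$. **In Steps 1–6 we condition on the event that the clock $a$ reaches $mW$ before $\tau$.** We show that the conditional expectation satisfies
$$\mathbb E\int1_{\{mW\le a\le(m+1)W\}}\,z\,da\le2^{-13}W. \tag{9}$$
The probabilities of the conditioning events sum to at most $1+A(\beta)/(\Lambda W)$. So (9) gives $A(2\beta)\le2^{-13}(A(\beta)+\Lambda W)$, which is (8).

### Step 1. The perturbation

Fix a phase $U\in[0,1]$ and let
$$T_k=\tau\wedge\inf\{s:a_s\ge mW+U+k\},\qquad0\le k\le W.$$
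For $k<W$, call $[T_k,T_{k+1}]$ the $k$th *stretch*. On it write $\alpha_s=a_s-mW-U-k$. A stretch is *complete* if $T_{k+1}<\tau$, in which case $\alpha$ runs from $0$ to $1$. Let $\nu$ be the number of complete stretches.

Let $\xi_0,\dots,\xi_{W-1}$ be independent uniform signs, independent of the spine. We add them to the filtration at the initial time. Put $\varphi(\alpha)=\min(\alpha,1-\alpha)$. Define $\gamma_s=\xi_k\varphi'(\alpha_s)z_s/\Lambda$ on the $k$th stretch, and $\gamma_s=0$ elsewhere. Let
$$X'_s=X_s+\int_{s_*}^s\gamma b.$$
We write $q',b',K',Y'$ for the quantities computed along $(I_s,X'_s)$.

We have $\int\gamma^2|b|^2\le W/\Lambda=\eta^4$, so $|X'_s-X_s|^2\le s-s_*$. Replacing $\xi$ by $-\xi$ reverses the displacement. Set
$$\zeta_s=\int_{s_*}^s\gamma|b|^2,\qquad Z_s=\int_{s_*}^s\gamma b\cdot dB+\frac12\int_{s_*}^s\gamma^2|b|^2,\qquad R_s=\frac{Y'_s}{Y_s}e^{-\zeta_s-Z_s}.$$
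On the $k$th stretch $\zeta_s=\xi_k\varphi(\alpha_s)$, so $|\zeta|\le\frac12$. Doob's inequality gives $\mathbb P(\sup|Z|>\eta)\lesssim\eta^2$.

By (7), between branchings
$$d\log R=y\cdot dB-\tfrac12|y|^2ds,\qquad y=b'-(1+\gamma)b.$$
At a branching, $R$ is multiplied by the ratio of the transition probabilities at $X'$ and at $X$. Thus $R$ is a positive martingale, equal to $1$ until $T_0$. Under $\mathbb P'=R_S\mathbb P$, the process $(I,X')$ is a spine with respect to the full filtration, and the signs retain their law.

Moreover, $\sqrt R+\frac18\int\sqrt R\,|y|^2$ is a supermartingale. Hence
$$\mathbb E\int_{s_*}^S\sqrt R\,|y|^2\le8. \tag{10}$$

### Step 2. One of two opposite perturbations has $R$ bounded below

With probability at least $1-C/\Gamma$, the following hold for both $\xi$ and $-\xi$:

* $\sup R\le\Gamma$, $\ \int\sqrt R\,|y|^2\le\Gamma$ and $\sup|Z|\le\eta$;
* after falling below $1/\Gamma$, the process $R$ never returns to $1/30$.

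This follows from (10) and the maximal inequality for positive martingales. Assume these properties.

As long as $s\le\tau$ and $K'_s\le1$, we have
$$q'_s=R_sY_se^{\zeta_s+Z_s+K'_s}\le e^2R_sY_s\le e^2\Gamma\delta<1. \tag{11}$$
So $K'$ cannot jump, and
$$K'_s\le e\int_{s_*}^s\sqrt{RY}\,(8|b|^2+2|y|^2)\le8e\sqrt\Gamma\,\kappa+2e\sqrt\delta\,\Gamma<1.$$
By continuity, (11) holds throughout $[s_*,\tau]$.

For $s<\tau$ condition (b) fails. By (11), one of the two values of $R_s$ then exceeds $1/(4e^2)>1/30$. Hence the two processes cannot both fall below $1/\Gamma$ before $\tau$.

Let $\mathcal G$ be the event that $R\ge1/\Gamma$ and $|Z|\le\eta$ on $[s_*,\tau)$. Let $\mathcal G^-$ be the same event for $-\xi$. We have proved
$$\mathbb P(\mathcal G\cup\mathcal G^-)\ge1-C/\Gamma. \tag{12}$$

### Step 3. Most stretches are good

Call a complete stretch *bad* if $\int|y|^2>1$ over it, or if $|\log(R_s/R_{T_k})|>\eta$ somewhere on it. Otherwise call it *good*.

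Let $T_k^*$ be the first time in the $k$th stretch at which $|\log(R_s/R_{T_k})|\ge\eta$, or $T_{k+1}$ if there is none. Put $\varrho_k=R_{T_k^*}/R_{T_k}$. Its conditional mean at time $T_k$ is $1$. Since $\sqrt R$ is a supermartingale,
$$\sum_k\mathbb E\sqrt{R_{T_k}}\,(\sqrt{\varrho_k}-1)^2=2\sum_k\mathbb E\big(\sqrt{R_{T_k}}-\sqrt{R_{T_k^*}}\big)\le2.$$
Together with (10), this bounds the expected number of bad stretches on $\mathcal G$ by $C\sqrt\Gamma\,\eta^{-2}$. Therefore
$$\mathbb P(\mathcal G,\ \text{more than }\eta W\text{ stretches are bad})\le C\sqrt\Gamma\,\eta. \tag{13}$$

### Step 4. A statistic of the perturbed path

Let $\chi(\alpha)=(\frac12-\alpha)_+$. If $T_k<\tau$, define for $s\ge T_k$
$$z'_s=z_{T_k}(Y'_s/Y'_{T_k})^\beta,\qquad\alpha'_s=\frac1\Lambda\int_{T_k}^sz'|b'|^2,\qquad\Theta'_k=\int_{T_k}^S\chi(\alpha')\min(z',2)\,d\alpha'.$$
Otherwise put $\Theta'_k=0$. In either case $0\le\Theta'_k\le1$.

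Let $\mathcal H_k$ be generated by $\xi_0,\dots,\xi_{k-1}$, the original path up to $T_k$, and the entire path $(I,X')$. Then $\Theta'_k$ is $\mathcal H_k$-measurable.

Under $\mathbb P'$, the sign $\xi_k$ is independent of $\mathcal H_k$. To see this, condition on all the signs. Both $R_{T_k}$ and the perturbed path up to $T_k$ depend only on the original path up to $T_k$ and on $\xi_0,\dots,\xi_{k-1}$. After $T_k$, by the strong Markov property, $(I,X')$ is a spine started from its current state. The joint law of these data therefore does not depend on $\xi_k$ or the later signs.

Thus the $\xi_k\Theta'_k$ are martingale differences under $\mathbb P'$. Azuma's inequality gives, for each $l\le W$,
$$\mathbb P'\Big(\Big|\sum_{k<l}\xi_k\Theta'_k\Big|>\eta W\Big)\le2e^{-1/(2\eta^2)}. \tag{14}$$

We compare $\Theta'_k$ with functionals of the original path. For a complete stretch, put
$$\Theta_k^\pm=\int_{T_k}^{T_{k+1}}\Xi_\pm(\alpha)\,z\,d\alpha,\qquad\Xi_\pm(\alpha)=\chi\Big(\int_0^\alpha e^{\pm\beta\varphi}\Big)e^{\pm2\beta\varphi(\alpha)}.$$
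On a good stretch with $|Z|\le\eta$, we claim that
$$|\Theta'_k-\Theta_k^{\xi_k}|\lesssim\eta. \tag{15}$$

Indeed, $Y'=RYe^{\zeta+Z}$ gives $z'=ze^{\beta\xi_k\varphi(\alpha)}(1+O(\eta))\le2$ on the stretch. The integrals over the stretch satisfy
$$\frac1\Lambda\int z|b|^2=1,\qquad\frac1\Lambda\int z|b'-b|^2\lesssim\frac1\Lambda.$$
By Cauchy–Schwarz, the measures $d\alpha'$ and $e^{\beta\xi_k\varphi(\alpha)}d\alpha$ differ there by $O(\eta)$ in total variation. In particular $\alpha'_{T_{k+1}}\ge e^{-1/8}-C\eta>\frac12$, so later times contribute nothing to $\Theta'_k$. Since $\chi$ is Lipschitz, (15) follows.

### Step 5. The correlation with the signs is small

Let $\mathcal G_l$ be the event that $T_l<\tau$, that $R\ge1/\Gamma$ and $|Z|\le\eta$ up to $T_l$, and that at most $\eta W$ of the first $l$ stretches are bad. On this event (15) gives
$$\sum_{k<l}|\Theta'_k-\Theta_k^{\xi_k}|\lesssim\eta W.$$
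The event $\mathcal G_l\cap\{|\sum_{k<l}\xi_k\Theta_k^{\xi_k}|>C\eta W\}$ is determined at time $T_l$, and $R_{T_l}\ge1/\Gamma$ on it. By (14), its $\mathbb P$-probability is at most $2\Gamma e^{-1/(2\eta^2)}$. Sum over $l$ and use (13). For $c_0$ small, we get
$$\mathbb P\Big(\mathcal G,\ \Big|\sum_{k<\nu}\xi_k\Theta_k^{\xi_k}\Big|>C\eta W\Big)\le\frac1\Gamma.$$

Now write
$$\sum_{k<\nu}\xi_k\Theta_k^{\xi_k}=D_U+\sum_{k<\nu}\xi_k\frac{\Theta_k^++\Theta_k^-}2,\qquad D_U=\sum_{k<\nu}\frac{\Theta_k^+-\Theta_k^-}2.$$
Under $\mathbb P$, the signs are independent of $\nu$ and of all the $\Theta_k^\pm$. So the signed sum on the right has second moment at most $W$. Chebyshev's inequality yields
$$\mathbb P(\mathcal G,\ |D_U|>C\eta W)\le2/\Gamma.$$
The variable $D_U$ does not involve the signs, so the same bound holds with $\mathcal G^-$. By (12),
$$\mathbb P(|D_U|>C\eta W)\le C/\Gamma. \tag{16}$$

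### Step 6. Averaging the phase

The function $\Xi=(\Xi_+-\Xi_-)/2$ satisfies $|\Xi|\lesssim\beta$. A change of variables gives
$$\int_0^1\Xi_\pm e^{\mp\beta\varphi}=\int_0^{1/2}\chi=\tfrac18.$$
Since $\varphi\ge0$, we have $\int\Xi_-\le\frac18$. Considering $\alpha\in[\frac18,\frac14]$ shows that $\int\Xi_+\ge\frac18+c\beta$. Hence $\int_0^1\Xi\ge c\beta$.

Extend $\Xi$ periodically. The complete stretches and the block in (9) differ by clock length at most $2$. So
$$D_U=\int1_{\{mW\le a\le(m+1)W\}}\,\Xi(a-U)\,z\,da+O(\beta).$$
In particular $|D_U|\lesssim\beta W$, and (16) gives $\mathbb E|D_U|\lesssim\eta W+\beta W/\Gamma$. Integrating over $U\in[0,1]$, we find
$$\mathbb E\int1_{\{mW\le a\le(m+1)W\}}\,z\,da\lesssim1+\frac{\eta W}\beta+\frac W\Gamma\lesssim\frac W\Gamma.$$
A sufficiently large absolute $\Gamma$ gives (9). This proves Lemma 4. ∎

## 5. Proof of Theorem 3

Let $F_J=F\cap E^0_{(1,2]}$. These sets increase to $F$ as $J\to\infty$. Start the spine at the root at time $0$, with initial density
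$$\rho_0=C_0^{-1}H_S1_{F_J}.$$
This defines a finite measure $\mathbb M$ on paths, of mass $\mathfrak m=|F_J|/C_0$. Let $\rho_I(s,\cdot)$ be the density of $X_s$ on the event $I_s=I$.

Proposition 5 says that $\rho_0\le q$. Hence we have the following domination.

**(D)** Up to time $s$ and on $\{I_s=I\}$, the measure $\mathbb M$ has density at most $Y_s\le1$ with respect to Brownian motion started from Lebesgue measure on $\mathbb T$.

Between branchings $\rho_I$ is smooth and solves $\partial_s\rho=\frac12\Delta\rho-\operatorname{div}(\rho b)$. At a branching $\rho_I=\rho_{I'}+\rho_{I''}$. Below, $\sum_I\iint$ denotes the sum over all nodes of the integral over $\mathbb T\times[s_j,s_{j+1}]$, where $j$ is the generation of $I$.

### 5.1. The energy of the flow

By (D) and Jensen's inequality,
$$\sum_I\iint\rho_I^{3/2}|b|^2\le\int\!\!\int_0^S\sqrt Y\,|b|^2\,ds\,d\mathbb M\le2\mathfrak m. \tag{17}$$
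The last step holds because $\sqrt Y|b|^2ds$ is $e^{-K/2}$ times the continuous part of $dK$.

Integration by parts gives
$$\frac d{ds}\int\tfrac43\rho^{3/2}\le-\frac14\int\rho^{-1/2}|\nabla\rho|^2+\int\rho^{3/2}|b|^2.$$
Branching decreases $\sum_I\int\rho_I^{3/2}$, and $\int\rho_0^{3/2}\le\mathfrak m$. Therefore
$$\sum_I\iint\rho_I^{-1/2}|\nabla\rho_I|^2\lesssim\mathfrak m. \tag{18}$$

### 5.2. An embedding inequality

For the root put $\theta_I(s)=2$. For any other node, let $\theta_I(s)$ move linearly from the right endpoint of its parent to $t_I$ during $[s_j,s_{j+1}]$. Then $\dot\theta_I\in\{0,-1\}$ and $\theta_I\in[t_I,t_I+|I|]$.

Put $r=2-s$, so that $2^{-j}\le r\le2^{1-j}$ in generation $j$. For a scalar or vector function $\Phi$ on $\mathbb T\times\mathbb R$ and $k\in\{0,1\}$, define
$$V_r^k\Phi(\theta)=\int_0^1a^kH_r\Phi_{\theta+ar}\,da.$$

**Lemma 6.** $\displaystyle\sum_I\iint\rho_I^{1/2}\,|V_r^k\Phi(\theta_I)|^2\lesssim\|\Phi\|_{L^2(\mathbb T\times\mathbb R)}^2.$

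*Proof.* Decompose $\Phi=\sum_{i\ge0}\Phi^i$ orthogonally, where the space-time frequencies $(\xi,\omega)$ of $\Phi^i$ satisfy $2^i\le1+|\xi|^2+|\omega|<2^{i+1}$. Fix $s$ in generation $j$ and put $\phi=V_r^k\Phi^i$. We claim that
$$\sum_{|I|=2^{-j}}\int_{\mathbb T}\rho_I^{1/2}|\phi(\theta_I)|^2\lesssim2^j2^{-|i-j|/4}\|\Phi^i\|^2. \tag{19}$$
The lemma follows by integrating in $s$, applying Minkowski's inequality in $i$, and applying Young's convolution inequality in $j$.

The one-dimensional Sobolev inequality on the essentially disjoint intervals $[t_I,t_I+|I|]$ gives
$$\sum_{|I|=2^{-j}}\|\phi(\theta_I)\|^2\le2^j\|\phi\|^2+2\|\phi\|\|\partial_t\phi\|\lesssim(2^j+2^i)\|\phi\|^2. \tag{20}$$
The multiplier of $V_r^k$ is $O\big((1+r|\xi|^2+r|\omega|)^{-1}\big)$. Hence $\|\phi\|\lesssim\min(1,2^{j-i})\|\Phi^i\|$. Since $\rho_I\le1$, this proves (19) for $i\ge j$.

For $i<j$, put $l=\lfloor(i+j)/2\rfloor$ and let $P$ denote the ancestor of $I$ in generation $l$. Along a path, write $\phi(X_s,\theta_I)$ as
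$$\phi(X_{s_l},t_P)+\big[\phi(X_s,t_P)-\phi(X_{s_l},t_P)\big]+\big[\phi(X_s,\theta_I)-\phi(X_s,t_P)\big].$$
Apply (D) at time $s_l$ to the first term and at time $s$ to the other two. By (20) in generation $l$, their squared $L^2(\mathbb M)$ norms are bounded respectively by
$$\sum_P\|\phi(t_P)\|^2\lesssim2^l\|\phi\|^2,$$
$$2^{j-l}(s-s_l)\sum_P\|\nabla\phi(t_P)\|^2\lesssim2^{j+i-l}\|\phi\|^2,$$
$$2^{j-l}2^{-l}\|\partial_t\phi\|^2\lesssim2^{j+2(i-l)}\|\phi\|^2.$$
The last bound uses $\theta_I\in\bar P$. Thus
$$\sum_{|I|=2^{-j}}\int\rho_I|\phi(\theta_I)|^2\lesssim2^j2^{-(j-i)/2}\|\phi\|^2.$$
Combining this with (20) by Cauchy–Schwarz proves (19). ∎

### 5.3. Testing the flow against $u$

Extend $u$, $\nabla u$ and $G$ by zero outside $1\le t\le4$. Only times in $[1,4]$ occur below. Summing over the nodes of the current generation, put
$$\Pi(s)=\sum_I\int\rho_I\,V_r^0u(\theta_I).$$
This function is continuous across branchings.

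Since $\dot\theta_I-a\le0$ and $\partial_tu\ge\operatorname{div}G$,
$$\frac d{ds}V_r^0u(\theta_I)\le-\tfrac12\Delta V_r^0u(\theta_I)-\operatorname{div}\big(V_r^1G+|\dot\theta_I|V_r^0G\big)(\theta_I).$$
When we differentiate $\Pi$, the Laplacians cancel. We obtain
$$\Pi'(s)\le\sum_I\int\Big[\rho_I|b|\,|V_r^0\nabla u|+|\nabla\rho_I|\big(|V_r^0G|+|V_r^1G|\big)\Big].$$
Let $\mathcal D=\int_1^4(\|\nabla u_t\|^2+\|G_t\|^2)dt$. Cauchy–Schwarz, (17), (18) and Lemma 6 give
$$\Pi(S)-\Pi(0)\lesssim\sqrt{\mathfrak m\,\mathcal D}.$$

By the hypothesis on $F$,
$$\Pi(0)=\frac1{2C_0}\int_{F_J}H_{S+2}\int_2^4u_t\,dt\,dx\le\frac{\mathfrak m}8.$$
At time $S$ we have $r=2^{-J}$, so $V_r^0u(t_I)-u_{t_I}\to0$ uniformly as $J\to\infty$. On $\{u_{t_I}\le\frac12\}$ we have $\rho_I\le q_I=4^{-J}$. These sets therefore carry total mass at most $2^{-J}|\mathbb T|$, and $\Pi(S)\ge\mathfrak m/2-o(1)$.

Letting $J\to\infty$ gives $|F|/C_0\lesssim\sqrt{|F|\mathcal D/C_0}$, so $|F|\lesssim\mathcal D$. This completes the proofs of Theorems 3 and 1. ∎

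## 6. Proof of Theorem 2

It suffices to show $|\{\mathcal R^*f>C\}|\lesssim\|f\|_1$ for $0\le f\in L^1\cap L^2(\mathbb R^n)$. We use [10, Theorem 1.2], which provides a decomposition
$$f=f_0+(-\Delta)^{1/2}u.$$
Here $0\le f_0\le1$, $\|f_0\|_1=\|f\|_1$, and $0\le u\in L^1\cap W^{1,2}$. The set $\Omega=\{u>0\}$ satisfies $|\Omega|\le\|f\|_1$.

Write $\mathcal R=\nabla(-\Delta)^{-1/2}$ and $P_y=e^{-y\sqrt{-\Delta}}$, and let $k_t$ be the kernel of $H_t$.

**Smoothing the truncation.** Put $m=n+1$ and $a=|x|^2/t$. The kernel of
$$\mathcal R_t=(2\pi)^{-1/2}\int_t^\infty\nabla H_s\,\frac{ds}{\sqrt s}$$
is the Riesz kernel multiplied by $\Pr(\chi_m^2\le a)$. By Chernoff's bound and Stirling's formula, it differs from the Riesz kernel truncated at $\sqrt{mt}$ by at most
$$c_n|x|^{-n}(a/m)^{m/2}e^{(m-a)/2}\lesssim\sqrt{a/m}\;k_t(x)\lesssim k_t(x)+k_{2t}(x).$$
The resulting error is $O(Mf)$.

By subordination, $P_y\mathcal R=(2\pi)^{-1/2}\int_0^\infty e^{-y^2/2s}\nabla H_s\,ds/\sqrt s$. For $\sqrt t\le y\le2\sqrt t$, Cauchy–Schwarz gives
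$$|\mathcal R_tf-P_y\mathcal Rf|\lesssim g_1:=\Big(\int_0^\infty|\nabla H_sf|^2ds\Big)^{1/2}.$$
Now average over these $y$ and use $P_y\mathcal Rf=P_y\mathcal Rf_0+\nabla P_yu$. We get
$$\mathcal R^*f\lesssim Mf+M|\mathcal Rf_0|+g_1+g_2,\qquad g_2^2=\int_0^\infty|\nabla P_yu|^2\frac{dy}y. \tag{21}$$

**The first three terms.** Theorem 1 gives $|\{Mf>1\}|\lesssim\|f\|_1$ and $\|M|\mathcal Rf_0|\|^2\lesssim\|f_0\|^2\le\|f\|_1$. Differentiating $\int(1-e^{-H_sf})$ in $s$ shows that
$$\int_0^\infty\!\!\int e^{-H_sf}|\nabla H_sf|^2\,dx\,ds\le2\|f\|_1.$$
Hence $\int_{\{Mf\le1\}}g_1^2\le2e\|f\|_1$.

**The last term.** Let $V=P_yu/y\geq0$. Since $\partial_yP_yu=P_y(f_0-f)$, we have $V\le1$ almost everywhere off $\Omega$, and $\|P_yu-u\|_1\le2y\|f\|_1$. Therefore
$$0\le\phi(y):=y\int(1-e^{-V})\,dx\le3y\|f\|_1.$$
Because $yV$ is harmonic,
$$\phi''(y)=-y\int e^{-V}|\nabla_{x,y}V|^2\,dx.$$
So $\phi$ is concave, and its bounds force $0\le\phi'\le3\|f\|_1$. Integrating $\phi''$ gives $\int_{\Omega^c}g_2^2\le3e\|f\|_1$.

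Applying Chebyshev's inequality to (21) outside $\Omega\cup\{Mf>1\}$ proves Theorem 2. ∎
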